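\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\res}{\mathfrak{e}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\s}{\sigma}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\I}{\infty}
\newcommand{\lec}{\lesssim}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\LR}[1]{\langle #1\rangle}
\newcommand{\EQ}[1]{\begin{equation}\begin{split} #1 \end{split}\end{equation}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

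\begin{document}
\subjclass{Primary 35L71; Secondary 35B44, 35B40, 35C08}
\keywords{Semilinear wave equation, blow-up surface, characteristic points, multi-solitons, damped Klein-Gordon equation}
\title[Polyhedral singularities of blow-up surfaces]{Polyhedral singularities of blow-up surfaces for the semilinear wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The blow-up surface of the focusing semilinear wave equation is studied near its characteristic points, in two and more space dimensions. We prove that every convex polyhedral cone with at least three faces, all tangent to the backward light cone, is the tangent cone of the blow-up surface of some finite energy solution. No symmetry is required. In dimensions two and three the result holds for all subconformal powers, and if the cone contains no line, then its vertex is an isolated characteristic point, away from which the surface is locally $C^1$ and spacelike. Conversely, the surface is asymptotically polyhedral at every point where the solution decomposes into solitons. We rewrite the equation in each backward light cone as a damped Klein-Gordon equation on the hyperbolic space, and compare the solutions attached to two nearby vertices. The shape of the surface is decided by the direction of the unstable modes of their difference. This direction is preserved, in spite of non-integrable soliton interactions, because of the translation symmetry of the original equation.
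\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
We study the geometry of blow-up for the semilinear wave equation
\EQ{ \label{NLW}
 \Box u:=\p_t^2u-\Delta u=f(u):=|u|^{p-1}u,\quad (u,\p_tu)(0)\in H^1(\R^N)\times L^2(\R^N),}
where $u$ is real valued, $N\ge2$, and
\EQ{ \label{range}
 1<p<p_\star(N):=\begin{cases} 5 &(N=2),\\ \frac{N}{N-2} &(N\ge3).\end{cases}}
For $N=2,3$ this is the whole subconformal range $p<\frac{N+3}{N-1}$, and for $N\ge4$ it is a part of it. We put
\EQ{
 a:=\frac2{p-1},\quad \al:=a-\frac{N-1}2>0,\quad \kappa:=(a(a+1))^{\frac1{p-1}}.}
By the finite speed of propagation, the solution has a maximal domain of the form $\{0\le t<T(x)\}$. Unless $T\equiv\I$, the function $T$ is $1$-Lipschitz, and its graph is called the \emph{blow-up surface}. A point $x_0$ is \emph{non-characteristic} if $T(x)\ge T(x_0)-\de|x-x_0|$ near $x_0$ for some $\de<1$. Otherwise it is \emph{characteristic}. The basic examples of blow-up are the Lorentz transforms of the ODE solution,
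\EQ{ \label{ode}
 \pm\kappa(1-|\nu|^2)^{a/2}(\nu\cdot x-t)^{-a},\quad |\nu|<1,}
which are singular on the spacelike planes $t=\nu\cdot x$. They are stationary in similarity variables, where they are called solitons.

Much is known about the spacelike part of blow-up surfaces. Caffarelli and Friedman \cite{CF} proved $C^1$ regularity for $N\le3$ under sign conditions on the data. Merle and Zaag \cite{MZ15,MZ16} proved that the non-characteristic points with the profile \eqref{ode} form an open set on which $T$ is $C^1$. Sufficiently smooth spacelike surfaces can be prescribed locally; see Cazenave, Martel and Zhao \cite{CMZ} and Kadar and Li \cite{KL}.

Characteristic points are well understood for $N=1$. Merle and Zaag \cite{MZ12a,MZ12b} showed that they exist, that they are isolated, and that the solution splits there into two or more solitons with alternating signs. The blow-up curve always has the same corner, $T(x)=T(x_0)-|x-x_0|+o(|x-x_0|)$. C\^ote and Zaag \cite{CZ} showed that every number of solitons occurs. The description has been extended to radial solutions away from the origin \cite{MZ11} and to complex valued solutions \cite{AJZ}.

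For $N\ge2$, planar and radial solutions give wedges with two faces. Beyond those, Merle and Zaag \cite{MZ18} constructed a solution for $N=2$, made of four solitons with the symmetries of the square, whose blow-up surface is asymptotic to the pyramid
\EQ{ \label{pyramid}
 t=T(0)-\max(|x_1|,|x_2|).}
As far as we know, this is still the only other known shape; see the recent survey \cite{Z}. In particular, there has been no example with an odd number of faces, and none whose tangent cone depends on three or more space variables.

So it is natural to ask which shapes the blow-up surface can take at a characteristic point. The purpose of this paper is to show that all convex polyhedral cones with three or more null faces occur, and that solitons can produce only polyhedral cones.

\subsection{The main results}
We first define soliton points. For $X=(X^0,X')$ and $Y=(Y^0,Y')$ in $\R^{1+N}$, let $(X|Y):=X^0Y^0-X'\cdot Y'$. Let
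\EQ{
 \Hy:=\{\xi\in\R^{1+N}\mid(\xi|\xi)=1,\ \xi^0>0\},\quad o:=(1,0),}
be the hyperbolic space and its origin. Its distance is given by $\cosh d(\xi,z)=(\xi|z)$. For $z\in\Hy$ we put
\EQ{
 Q_z(\xi):=\kappa(\xi|z)^{-a},\quad \nu(z):=z'/z^0.}
Let $U:=\chi(t)u$, where $\chi$ is smooth, vanishes for $t\le t_1$ and equals $1$ for $t\ge t_2$, with $0<t_1<t_2<\inf T$. For a vertex $P\in\R^{1+N}$, define
\EQ{ \label{def v}
 v_P(\tau,\xi):=e^{-a\tau}U(P-e^{-\tau}\xi),\quad(\tau,\xi)\in\R\times\Hy.}
The same change of variables, with $P=0$, sends \eqref{ode} with $\nu=\nu(z)$ to $\pm Q_z$. We say that a point $P$ of the blow-up surface is a \emph{$K$-soliton point} if there are signs $\s_j$ and $C^1$ curves $z_j(\tau)\in\Hy$, $j=1,\dots,K$, such that as $\tau\to\I$
\EQ{ \label{Ksol}
 &\Bigl\|v_P(\tau)-\sum_{j}\s_jQ_{z_j(\tau)}\Bigr\|_{H^1(\Hy)}+\|\p_\tau v_P(\tau)\|_{L^2(\Hy)}\to0,\\
 &d(z_i,z_j)\to\I\quad(i\ne j),\qquad|\dot z_j|\to0.}

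\begin{theorem} \label{thm:main}
Assume \eqref{range}, and let $\Omega\subset\R^N$ be any set of $k\ge3$ unit vectors. Then there is a solution of \eqref{NLW} with compactly supported initial data such that
\EQ{ \label{cone}
 T(x)=1+\min_{\om\in\Omega}\om\cdot x+o(|x|)\quad(x\to0).}
In particular, $x=0$ is characteristic. The vertex $(1,0)$ is a $(k+1)$-soliton point.

Suppose in addition that $N\le3$ and that $\Omega$ is not contained in an affine hyperplane. Then there is $\de>0$ such that on $0<|x|<\de$, the function $T$ is $C^1$, $|\na T|<1$, and $(T(x),x)$ is a $1$-soliton point with the positive sign. Hence $0$ is an isolated characteristic point.
\end{theorem}

The condition on affine hyperplanes always holds for $N=2$. The sections of the cone \eqref{cone} at fixed times include all convex polytopes circumscribed about a sphere centered at $0$. Thus we obtain a pyramid over an arbitrary triangle for $N=2$, and over an arbitrary tetrahedron or the cube for $N=3$. The solution is new even for the shape \eqref{pyramid}. The surface in \cite{MZ18} is not differentiable along the edges, whereas our edges are rounded at every positive distance from the vertex.

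The shape is obtained from the following general statement.

\begin{theorem} \label{thm:shape}
Assume \eqref{range}, and let $(T(x_0),x_0)$ be a $K$-soliton point of any solution of \eqref{NLW}, with any signs. Then, as $x\to0$,
\EQ{ \label{shape}
 T(x_0+x)=T(x_0)+\min_{1\le j\le K}\nu\bigl(z_j(-\log|x|)\bigr)\cdot x+o(|x|).}
\end{theorem}

Along any sequence of times, at most one of the centers $z_j$ stays bounded. Hence every tangent cone of the surface at a soliton point is a convex polyhedral cone, all of whose faces are null with at most one exception.

\subsection{Difficulties and ideas}
The function \eqref{def v} solves a damped Klein-Gordon equation on $\Hy$, up to a decaying source. The vertex $P$ lies below the blow-up surface if $v_P$ decays, and above it if $v_P$ blows up. So the surface near a soliton point is a section of the threshold between decay and blow-up near a multi-soliton.

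For $2$-solitons of the damped Klein-Gordon equation on $\R^N$, this threshold was determined by Ishizuka and Nakanishi \cite{IN}, and our picture of it parallels theirs. They compare two solutions near the $2$-soliton, and read off the fate of each soliton from the direction of the vector of unstable modes of the difference. The interaction of the solitons is of order $1/t$, so it could rotate that vector before the solitons collapse. Their key observation is that a symmetry prevents the rotation.

We meet the same difficulty, but their reflection symmetry is special to two solitons. We use the translation invariance of \eqref{NLW}, which is a hidden symmetry of the damped equation. The two functions $v_P$ and $v_{P+X}$ come from the same $U$. As a result, the unstable mode of their difference at $z_j$ is proportional to $e^\tau(X|z_j)$ until it becomes of order one. Hence the surface is the envelope of the planes $(X|z_j)=0$. The comparison of two vertices, and the successive loss of solitons, were used by Merle and Zaag \cite{MZ12b,MZ18} in the usual similarity variables. In the Lorentz invariant variables \eqref{def v}, the argument needs neither a rate in \eqref{Ksol} nor a law of motion for the centers.

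Next we need a multi-soliton whose centers escape in arbitrary given directions. We put one positive soliton in each direction, and one negative soliton in the middle, which pushes the others away. Such stars were constructed on $\R^N$ under symmetry assumptions in \cite[Section 13]{IN} and by C\^ote and Du \cite{CD}. There the attraction between the outer solitons is a real obstruction. For instance, there is no star with six rays in $\R^2$ \cite{I}. On $\Hy$, the distance between two outer solitons is asymptotically twice their distance to the middle, whatever the angles are, so their attraction is negligible. The forces on the middle soliton balance at the conformal barycenter \cite{DE} of $\Omega$, and the plane of that soliton does not contribute a face. The solution is selected by a topological argument, as in \cite{CZ,CMYZ}.

Finally, near an edge several positive solitons survive the collapse, and then attract each other. This is the soliton merger pointed out in \cite{IN}, and we do not try to follow it. Instead we use the positivity of the fundamental solution for $N\le3$ to control the negative part of $v_P$. A \L ojasiewicz inequality then shows that only one soliton remains in the end.

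\subsection{Remaining questions}
For $N\ge4$ we do not cover all subconformal powers, and we do not prove that the vertex is isolated. Theorem \ref{thm:shape} assumes the decomposition \eqref{Ksol}. It leaves open whether a tangent cone at a soliton point can have both a spacelike face and null faces, or consist of a single null plane. Stability with respect to the initial data is not discussed.

\subsection{Structure of the paper}
In Section \ref{sect:var}, we derive the damped equation and a uniform bound on its global solutions. Section \ref{sect:Q} concerns the single soliton, and Section \ref{sect:exp} the expansion around multi-solitons. The stars are constructed in Section \ref{sect:star}. Section \ref{sect:col} contains the difference estimate and the proof of Theorem \ref{thm:shape}. The merger is treated in Section \ref{sect:merge}, and Theorem \ref{thm:main} is proved in Section \ref{sect:proof}.

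\subsection{Notation}
Function spaces are on $\Hy$ unless another set is indicated. We write $\|\cdot\|_r$ for the $L^r$ norm, $\LR{\cdot,\cdot}$ for the $L^2$ pairing, and $B_\varrho(z)$ for the balls of $\Hy$. A dot means $\p_\tau$. Let $\cH:=H^1\times L^2$, $\vec v:=(v,\dot v)$ and $\vec Q_z:=(Q_z,0)$. The open forward light cone is denoted by $\Gamma$. The letters $C$ and $c$ stand for large and small positive constants, and $X\lec Y$ means $X\le CY$.

\section{Hyperbolic similarity variables} \label{sect:var}
\subsection{The damped equation}
It is convenient to replace the initial data by a source. Let $g\in L^2(\R^{1+N})$ be supported in a slab $t_1\le t\le t_2$, and consider
\EQ{ \label{forced}
 \Box U=f(U)+g,\quad U=0\ \text{ for }t<t_1.}
A solution in a cone $P-\Gamma$ means a distribution solution in $L^{2p}_{loc}$. Then $\Box U\in L^2_{loc}$. By the linear energy inequality, $U$ has locally finite energy on spacelike planes and hyperboloids, and it is unique. The union of all cones carrying a solution has the form $\{t<T(x)\}$. If $u$ solves \eqref{NLW}, then $\chi u$ solves an equation \eqref{forced} with the same $T$. From now on we work with \eqref{forced}, and use the definitions \eqref{def v} and \eqref{Ksol} for it. The vertices $P$ range over a fixed bounded set.

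In the coordinates $(t,x)=P-e^{-\tau}\xi$ we have
\[
 \Box=e^{2\tau}(\p_\tau^2-(N-1)\p_\tau-\Delta_\Hy),\quad dtdx=e^{-(N+1)\tau}d\tau d\xi.
\]
Since $ap=a+2$, the function $v=v_P$ solves
\EQ{ \label{DKG}
 \ddot v+2\al\dot v+Av=f(v)+G,\quad A:=-\Delta_\Hy-\tfrac{(N-1)^2}4+\al^2,}
with $G=G_P:=e^{-(a+2)\tau}g(P-e^{-\tau}\xi)$. Both $v$ and $G$ vanish for $\tau\le-C$, and $\|e^{(\al+1)\tau}G\|_{L^2(\R\times\Hy)}\le\|g\|_{L^2}$. In particular,
\EQ{ \label{G}
 \int_\tau^\I\|G(s)\|_2^2\,ds\lec\min(1,e^{-2\tau}).}

The spectrum of $A$ is $[\al^2,\I)$. We take $\LR{Av,v}^{1/2}$ as the norm of $H^1$, and the dual norm on $H^{-1}$. By the spectral theorem, the propagator $S(\tau)$ on $\cH$ of the left side of \eqref{DKG} satisfies
\EQ{ \label{free}
 \|S(\tau)\|\lec e^{-\al\tau/2},\quad(A^{-1}F,0)=\int_0^\I S(s)(0,F)\,ds\quad(F\in L^2).}
The exponent $2p$ is Sobolev subcritical by \eqref{range}. So $f:H^1\to L^2$ is $C^1$, its derivative is uniformly continuous on bounded sets, and by interpolation
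\EQ{ \label{holder}
 \|f(v)-f(w)\|_2\lec\|v-w\|_2^c\quad\text{on bounded subsets of }H^1.}
Hence \eqref{DKG} is locally well-posed in $\cH$. For every $P$, we may define $v_P$ as the maximal solution with source $G_P$ that vanishes for very negative $\tau$. Since $G_P$ is continuous in $P$ with values in $L^2(\R\times\Hy)$, the state $\vec v_P(\tau)$ depends continuously on $P$. The sets $\{\tau\le\tau_1,\ t\ge t_1\}$ are compact in $P-\Gamma$ and exhaust its part in $t\ge t_1$. Therefore \emph{$v_P$ is global if and only if $P$ is on or below the blow-up surface}.

These two cases are distinguished as follows. If $P$ is strictly below the surface, then
\EQ{ \label{inside}
 \int e^{(2\al+2)\tau}\|v_P\|_{2p}^{2p}\,d\tau=\int_{P-\Gamma}|U|^{2p}\,dtdx<\I.}
So a global $v_P$ satisfying \eqref{Ksol} with $K\ge1$ has its vertex on the surface. On the other hand, there is $\e_0>0$ such that
\EQ{ \label{small}
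 \|\vec v_P(\tau)\|_\cH<\e_0\ \text{ for some }\tau\ge1/\e_0\implies P\text{ is strictly below the surface}.}
Indeed, the hypothesis holds for all nearby vertices as well, and the corresponding solutions are global by \eqref{G}, \eqref{free} and the small data argument.

\subsection{Uniform bound on global solutions}
Define
\EQ{
 &J(v):=\tfrac12\|v\|_{H^1}^2-\tfrac1{p+1}\|v\|_{p+1}^{p+1},\quad J'(v)=Av-f(v),\\
 &E(\vec v):=J(v)+\tfrac12\|\dot v\|_2^2,\quad\res(\vec v):=\|\dot v\|_2+\|J'(v)\|_{H^{-1}}.}
Then $\p_\tau E(\vec v)=-2\al\|\dot v\|_2^2+\LR{G,\dot v}$. The next lemma adapts the concavity argument of \cite{Le,AM} and the interpolation argument of \cite{MZ03}.

\begin{lemma} \label{lem:bound}
There is $C_0$ such that every global $v=v_P$ satisfies
\EQ{ \label{bound}
 \sup_\tau\|\vec v(\tau)\|_\cH+\int_\R\|\dot v\|_2^2\,d\tau\le C_0.}
Moreover, $E(\vec v)$ has a limit $E_\I$ and $\res(\vec v)\to0$ as $\tau\to\I$.
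\end{lemma}
\begin{proof}
Let
\[
 M_0:=\tfrac12\|v\|_2^2+\al\int_{-\I}^\tau\|v\|_2^2,\quad D:=\|\dot v\|_2^2+2\al\int_{-\I}^\tau\|\dot v\|_2^2.
\]
Then
\begin{align*}
 \dot M_0&=\LR{v,\dot v}+\al\|v\|_2^2=\LR{v,\dot v}+2\al\int_{-\I}^\tau\LR{v,\dot v},\\
 \ddot M_0&=\tfrac{p+3}2\|\dot v\|_2^2+\tfrac{p-1}2\|v\|_{H^1}^2-(p+1)E(\vec v)+\LR{G,v}.
\end{align*}
We insert the energy identity, integrated from $-\I$. Both $\frac{p+3}2$ and $p+1$ exceed $2$. So for large $C$, the function $M:=M_0+C\int_{-\I}^\tau\int_{-\I}^s\|G\|_2^2$ satisfies
\EQ{ \label{concave}
 &\ddot M\ge(2+c)D+c\|\vec v\|_\cH^2-C,\\
 &|\dot M|\le C\|\vec v\|_\cH^2+C,\quad|\dot M|\le(2MD)^{1/2}+C.}
Hence there are $C_1,c_1>0$ such that $|\dot M|\ge C_1$ implies $M\ddot M\ge(1+c_1)\dot M^2$. Since $\dot M$ vanishes initially, we get $\dot M\ge-C_1$. If $\dot M$ exceeded $C_1$, it would stay above $C_1$, and $M^{-c_1}$ would be positive, strictly decreasing and concave on a half line. Thus $|\dot M|\le C_1$.

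Integrating \eqref{concave} over unit intervals, we obtain uniform bounds on $\int_\R\|\dot v\|_2^2$ and $\int_\tau^{\tau+1}\|\vec v\|_\cH^2$, and then on $|E(\vec v)|$ and $\int_\tau^{\tau+1}\|v\|_{p+1}^{p+1}$. For $r:=\frac{p+3}2\in(2,p+1)$ we have
\[
 |\p_\tau\|v\|_r^r|\lec\|v\|_{p+1}^{p+1}+\|\dot v\|_2^2,
\]
so $\|v(\tau)\|_r$ is bounded. The Gagliardo-Nirenberg inequality, summed over a covering of $\Hy$ by unit balls with bounded overlap, gives $\|v\|_{p+1}\lec\|v\|_{H^1}^\theta\|v\|_r^{1-\theta}$ with the Euclidean exponent $\theta$. The condition $\theta(p+1)<2$ is equivalent to $p<\frac{N+3}{N-1}$. So the bound on $E$ yields \eqref{bound}, and the energy identity shows that $E_\I$ exists.

Finally, \eqref{free}, \eqref{holder} and the Duhamel formula give
\[
 \|\vec v(\tau)-(A^{-1}f(v(\tau)),0)\|_\cH\lec\int_0^\I e^{-\al s/2}\bigl[\|v(\tau-s)-v(\tau)\|_2^c+\|G(\tau-s)\|_2\bigr]ds.
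\]
The right side tends to $0$ by \eqref{G} and \eqref{bound}, and the left side is equivalent to $\res(\vec v)$.
\end{proof}

\section{Basic properties of the soliton} \label{sect:Q}
We have $Q_z\in H^1$ because $2a>N-1$, and $AQ_z=Q_z^p$. For $\be<1$, define the generalized solitons (cf.~\cite{MZ12b})
\EQ{ \label{gen}
 Q_{z,\be}(\xi):=\kappa((\xi|z)-\be)^{-a},\quad\vec Q_{z,\be}:=(Q_{z,\be},\be\p_\be Q_{z,\be}).}
The solution \eqref{ode}, seen from the vertex $X$, is $\pm Q_{z,\be}$ with $\be=e^\tau(X|z)$. Hence $\vec Q_{z,\mu e^\tau}$ solves \eqref{DKG} with $G=0$ for any constant $\mu$, as long as $\mu e^\tau<1$. The following facts are immediate from \eqref{gen}.
\begin{itemize}
\item For $\be\le1-\eta<1$, the function $Q_{z,\be}$ and its derivatives of order at most two by $\na_\xi$, $\na_z$ and $\be\p_\be$ are bounded by $C_\eta Q_z$.
\item As $\be\to-\I$, we have $\|\vec Q_{z,\be}\|_\cH+\|Q_{z,\be}\|_\I\to0$.
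\item As $\be\to1$, we have $\|Q_{z,\be}\|_{p+1}\to\I$.
\end{itemize}

\subsection{The linearized operator}
Let $L_z:=A-f'(Q_z)$, and let $\psi_z$ be the multiple of $(\xi|z)^{-a-1}$ normalized in $L^2$. Differentiating the above family of solutions in $\mu$ and in $z$, we get
\EQ{
 L_z\psi_z=-(2\al+1)\psi_z,\quad L_z\na_zQ_z=0.}
There are no other non-positive modes (cf.~\cite{MZ16}). To see this, let $z=o$ and write $\phi=(\xi^0)^{-a}W(y)$ with $y=\nu(\xi)$ in the unit ball. Then
\EQ{ \label{ball}
 &A\phi=(\xi^0)^{-a-2}(\cL+a(a+1))W,\\
 &\cL:=-\Delta_y+(y\cdot\na)^2+(2a+1)y\cdot\na,}
while $f'(Q_o)=(a+1)(a+2)(\xi^0)^{-2}$ and $(\xi^0)^{-2a-2}d\xi=(1-|y|^2)^\al dy$. The operator $\cL$ is symmetric for this measure, and acts as $l(l+2a+1)$ on the orthogonal polynomials of degree $l$. Let $W_l$ be the corresponding components of $W$. For $\phi\in C_c^\I$, and then by density for $\phi\in H^1$, we get
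\[
 \LR{L_o\phi,\phi}\ge-(2a+2)\|W_0\|^2+(2a+4)\sum_{l\ge2}\|W_l\|^2
\]
in the weighted $L^2$ norm. So $L_o$ has only one negative eigenvalue. If $L_o\phi=0$, then pairing with $Q_o$ gives $W_0=0$, and so $W$ is linear. Thus $\ker L_z$ is spanned by $\na_zQ_z$. The rest of the spectrum is bounded below by a positive constant, since the essential spectrum is $[\al^2,\I)$.

Let $S_z(\tau)$ be the propagator of $\ddot w+2\al\dot w+L_zw=0$, and put
\EQ{
 \pi_z(w_1,w_2):=\tfrac1{2\al+2}\LR{w_2+(2\al+1)w_1,\psi_z}.}
The characteristic roots are $1$ and $-2\al-1$ on $\psi_z$, and $0$ and $-2\al$ on the kernel. Hence the spectral theorem yields, in the operator norm on $\cH$,
\EQ{ \label{S1}
 S_z(\tau)=e^\tau(\psi_z,\psi_z)\pi_z+\Pi_z+O(e^{-c\tau})\quad(\tau\ge0),}
where $\Pi_z(w_1,w_2)=(w,0)$, and $w$ is the $L^2$ projection of $w_1+\frac1{2\al}w_2$ onto $\ker L_z$.

\subsection{Positive stationary solutions}
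The next lemma is used only in Section \ref{sect:merge}. It is contained in \cite{DSWZ}, except when $N=2$ and $p>1+2\sqrt2$. We cover all cases by combining the symmetry result of \cite{DSWZ} with Obata's identity \cite{O}.

\begin{lemma} \label{lem:unique}
If $0\le\phi\in H^1\setminus\{0\}$ and $A\phi=\phi^p$, then $\phi=Q_z$ for some $z\in\Hy$.
\end{lemma}
\begin{proof}
We have $\phi>0$ by the maximum principle. In the half space model $\{x_N>0\}$ of $\Hy$, put $w:=x_N^{-a}\phi$ and $b:=2\al+1>1$. Then $\int x_N^b|\na w|^2dx=\|\phi\|_{H^1}^2$, and
\[
 -\operatorname{div}(x_N^b\na w)=x_N^bw^p,\quad p+1=\frac{2(N+b)}{N+b-2}.
\]
This holds against all test functions of finite weighted Dirichlet integral, since those supported away from the boundary are dense for $b>1$. By \cite[Theorem 1.6]{DSWZ}, the Kelvin transform onto a suitable ball turns every positive solution of this problem into a radial function, which is positive and continuous on the closed ball. In our terms, $\phi$ is radial about some $z$, and $\phi/Q_z$ has a positive limit at infinity. We may assume $z=o$.

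Regard $W$ in \eqref{ball} as a function of $\theta\in[0,\pi/2]$, where $|y|=\sin\theta$. With $n:=2a+2$ and $\varpi:=\sin^{N-1}\theta\cos^{n-N}\theta$, the equation is
\[
 \varpi^{-1}(\varpi W')'=a(a+1)W-W^p.
\]
Since $W$ is bounded and $n-N>1$, the limit of $\varpi W'$ at $\pi/2$ must be zero. So $W'=O(\cos\theta)$ and $W''=O(1)$. Put
\[
 h:=W^{-1/a},\quad(\la_1,\la_2,\la_3):=(h'',h'\cot\theta,-h'\tan\theta).
\]
Let $\bar\la$ be the mean of the $\la_i$ with the weights $1$, $N-1$, $n-N$, and let $e_i:=\la_i-\bar\la$. The equation becomes $h\bar\la=\frac12(h'^2-h^2)+\frac1{an}$, whose derivative is $h(\bar\la'+h')=h'e_1$. We also have
\[
 \la_2'=(e_1-e_2)\cot\theta-h',\quad\la_3'=-(e_1-e_3)\tan\theta-h'.
\]
Therefore
\[
 e_1'=(n-1)h^{-1}h'e_1-(N-1)(e_1-e_2)\cot\theta+(n-N)(e_1-e_3)\tan\theta,
\]
and so
\[
 (\varpi h^{1-n}h'e_1)'=\varpi h^{1-n}\bigl[e_1^2+(N-1)e_2^2+(n-N)e_3^2\bigr].
\]
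The integral of the left side over $(0,\pi/2)$ is zero. Hence $\la_2=\la_3$, which means that $W$ is constant. Thus $W=\kappa$.
\end{proof}

\section{Expansion around multi-solitons} \label{sect:exp}
This section is the hyperbolic counterpart of the expansions in \cite{CMYZ,IN}. The terms are grouped so as to allow all $p>1$. For finitely many centers $z=(z_j)_j$ and signs $\s_j$, let
\EQ{
 &Q_j:=Q_{z_j},\quad R:=\sum_j\s_jQ_j,\quad V:=\sum_jf'(Q_j),\\
 &d_{ij}:=d(z_i,z_j),\quad q:=\max_{i\ne j}e^{-ad_{ij}},\quad\ga:=\tfrac14\min(1,1/a),}
where $q:=0$ if there is only one center. We always assume that $q$ is small.

\subsection{Soliton interactions}
Fix $i\ne j$ and $d=d_{ij}$. After an isometry, $z_i=o$ and $z_j=(\cosh d,\sinh d,0)$. Use the coordinates
\[
 \xi=(\LR y\cosh s,\LR y\sinh s,y),\quad(s,y)\in\R\times\R^{N-1},\quad\LR y:=\sqrt{1+|y|^2}.
\]
Then $d\xi=dsdy$, $Q_i=\kappa\LR y^{-a}\sech^as$, and $Q_j=\kappa\LR y^{-a}\sech^a(s-d)$. In the following integrals, the integration in $y$ factors out and converges, since $2a>N-1$. First,
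\[
 I(d):=\LR{Q_i^p,Q_j}=C\int_\R\sech^{a+2}s\,\sech^a(s-d)\,ds.
\]
Writing $\sech^a(s-d)=2^ae^{a(s-d)}(1+e^{2(s-d)})^{-a}$, we find a constant $c_I>0$ such that
\EQ{ \label{I}
 I(d)=c_Ie^{-ad}(1+O(e^{-d})),\quad I'(d)=-ac_Ie^{-ad}(1+O(e^{-d})).}
Next, let $\Sigma_i$ be the set where $Q_i=\max_lQ_l$. It is contained in $\{s\le d/2\}$, so
\EQ{ \label{cell}
 \int_{\Sigma_i}(Q_i^{p-1}Q_j^2+Q_iQ_j^p)\lec d(e^{-2ad}+e^{-(a+1)d})\lec q^{1+2\ga}.}
We also have $\LR{Q_i,Q_j}\lec de^{-ad}\lec q^{1/2}$.

\begin{lemma} \label{lem:int}
We have $\|J'(R)\|_2\lec q^{1/2+\ga}$ and
\EQ{ \label{JR}
 J(R)=\sum_jJ(Q_j)-\sum_{i<j}\s_i\s_jI(d_{ij})+O(q^{1+2\ga}).}
If $\|r\|_{H^1}\le1$, then
\EQ{ \label{force}
 \LR{J'(R+r),\na_{z_i}Q_i}=-\sum_{j\ne i}\s_j\na_{z_i}I(d_{ij})+O(q^{1+2\ga}+\|r\|_{H^1}^2).}
\end{lemma}
\begin{proof}
On $\Sigma_i$ we have
\begin{align*}
 &|J'(R)|=\Bigl|f(R)-\sum_j\s_jQ_j^p\Bigr|\lec\sum_{j\ne i}Q_i^{p-1}Q_j,\\
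 &\frac{|R|^{p+1}-\sum_jQ_j^{p+1}}{p+1}=\sum_{j\ne i}\bigl[\s_i\s_jQ_i^pQ_j+O(Q_i^{p-1}Q_j^2)\bigr].
\end{align*}
The first line and \eqref{cell} give the bound on $J'(R)$. On $\Sigma_l$ with $l\ne i$, we have $Q_i^pQ_j\le Q_lQ_i^p$. So \eqref{cell} also gives
\EQ{ \label{off}
 \int_{\Hy\setminus\Sigma_i}Q_i^pQ_j\lec q^{1+2\ga}.}
Together with $\LR{AQ_i,Q_j}=I(d_{ij})$ and the second line, this proves \eqref{JR}.

Let $Z$ be a component of $\na_{z_i}Q_i$ in an orthonormal frame, so that $|Z|\le aQ_i$ and $L_{z_i}Z=0$. Put $v:=R+r$ and $w_j:=v-\s_jQ_j$. Then
\[
 -\LR{J'(v),Z}=\int\bigl[f(v)-\s_iQ_i^p-f'(Q_i)w_i\bigr]Z.
\]
By \eqref{cell}, the integral of $F_j:=Q_j^{p-1}w_j^2+|w_j|^{p+1}$ over $\Sigma_j$ is $O(q^{1+2\ga}+\|r\|_{H^1}^2)$ for each $j$. On $\Sigma_i$, the integrand above is $O(F_i)$, as we see by separating the cases $|w_i|\le Q_i/2$ and $|w_i|>Q_i/2$. On $\Sigma_j$ with $j\ne i$, it differs from $\s_jQ_j^pZ$ by at most a constant times
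\[
 Q_i(Q_j^{p-1}|w_j|+|w_j|^p)+Q_i^p(Q_j+|r|)\lec F_j+Q_j^{p-1}Q_i^2+Q_jQ_i^p+r^2.
\]
Now \eqref{force} follows from \eqref{cell}, \eqref{off} and $\LR{Q_j^p,\na_{z_i}Q_i}=\na_{z_i}I(d_{ij})$.
\end{proof}

\subsection{Modulation of the centers}
Let $v$ solve \eqref{DKG} with $G=0$, and suppose that $\vec v$ stays close to sums of well separated solitons on some interval. By the implicit function theorem, we can choose $C^1$ centers such that $\vec r:=(r,\dot v)$, with $r:=v-R$, is small and satisfies
\EQ{ \label{orth}
 \LR{\dot v+2\al r,\na_{z_j}Q_j}=0,\quad\text{that is,}\quad\Pi_{z_j}\vec r=0,}
for all $j$. The unstable modes are $b_j:=\pi_{z_j}\vec r$.

We have $\p_\tau(\dot v+2\al r)=-J'(v)-2\al\dot R$. Differentiating \eqref{orth}, we get
\[
 \tfrac{2\al}N\|\na_zQ_z\|_2^2\,\s_i\dot z_i=-\LR{J'(v),\na_{z_i}Q_i}+O\bigl((q^{1/2}+\|\vec r\|_\cH)|\dot z|\bigr).
\]
By \eqref{I} and \eqref{force}, there is a constant $c_*>0$ such that
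\EQ{ \label{eq z}
 \dot z_i=-c_*\sum_{j\ne i}\s_i\s_je^{-ad_{ij}}\na_{z_i}d_{ij}+O(q^{1+2\ga}+\|\vec r\|_\cH^2).}
In the next two formulas, $o(\cdot)$ refers to the limit $q+\|\vec r\|_\cH\to0$. Using Lemma \ref{lem:int}, \eqref{eq z} and $\|f'(R)-V\|_\I=o(1)$, we obtain
\begin{align}
 \p_\tau\vec r&=\begin{pmatrix}0&1\\V-A&-2\al\end{pmatrix}\vec r+O(q^{1/2+\ga})+o(\|\vec r\|_\cH), \label{eq r}\\
 \dot b&=b+O(q^{1/2+\ga})+o(\|\vec r\|_\cH). \label{eq b}
\end{align}
The errors in \eqref{eq r} are measured in $\cH$.

\subsection{The linearized flow}
Let $S_V$ be the propagator of the linear part of \eqref{eq r} with the centers frozen. For each fixed $M$,
\EQ{ \label{super}
 \sup_{0\le s\le M}\Bigl\|S_V(s)-S(s)-\sum_j(S_{z_j}(s)-S(s))\Bigr\|\to0\quad(q\to0).}
Indeed, let $\cV_j(w_1,w_2):=(0,f'(Q_j)w_1)$. Then $S+\sum_j(S_{z_j}-S)$ solves the equation of $S_V$ up to the error
\[
 \sum_{i\ne j}\int_0^s\cV_iS(s-s')\cV_jS_{z_j}(s')\,ds'.
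\]
The norm of $\cV_iS(s)\cV_j$ tends to $0$ uniformly for $s\le M$, by the decay of the potentials and the finite speed of propagation.

Combining \eqref{super} with \eqref{free} and \eqref{S1}, we conclude that under \eqref{orth},
\EQ{ \label{lin}
 \|S_V(s)\vec r\|_\cH\le(Ce^{-cs}+o(1))\|\vec r\|_\cH+Ce^s|b|\quad(0\le s\le M),}
where $C$ and $c$ do not depend on $M$.

\section{Construction of stars} \label{sect:star}
\begin{prop} \label{prop:star}
Let $\om_1,\dots,\om_k$ be distinct unit vectors, with $k\ge3$ and $\sum_j\om_j=0$. Put
\EQ{
 \bar\rho(\tau):=a^{-1}\log(ac_*\tau),\quad\bar z_j(\tau):=(\cosh\bar\rho,\om_j\sinh\bar\rho).}
Then there is a solution $v$ of \eqref{DKG} with $G=0$ on some interval $[m,\I)$, such that $\vec v(m)$ has compact support and
\EQ{ \label{star}
 \Bigl\|\vec v(\tau)+\vec Q_o-\sum_{j=1}^k\vec Q_{\bar z_j(\tau)}\Bigr\|_\cH\to0\quad(\tau\to\I).}
\end{prop}
\begin{proof}
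We use the decomposition \eqref{orth} with $\s_0=-1$ and $\s_1=\dots=\s_k=1$.

\emph{Step 1: Coordinates.} Write
\[
 z_0=(\LR x,x),\quad z_j=(\cosh\rho_j,\theta_j\sinh\rho_j),\quad\rho_j=\bar\rho+y_j,\quad|\theta_j|=1.
\]
Let $\vartheta\in\R^{k(N-1)}$ collect the normal coordinates of the $\theta_j$ about the $\om_j$. For $\zeta:=(x,y)\in\R^{N+k}$, define
\[
 B_j(x):=\log(\LR x-\om_j\cdot x),\quad\Psi(\zeta):=\sum_{j=1}^k\bigl[a^{-1}e^{-a(y_j+B_j(x))}+y_j\bigr].
\]
Since $\sum\om_j=0$, we have
\[
 \Psi(\zeta)=\Psi(0)+\frac a2\sum_j(y_j-\om_j\cdot x)^2-\frac12\sum_j\bigl(|x|^2-(\om_j\cdot x)^2\bigr)+O(|\zeta|^3).
\]
The last sum is positive definite in $x$, because the $\om_j$ are not all parallel. So the symmetric matrix $\mathsf H:=a^{-1}\na^2\Psi(0)$ is invertible. Split $\zeta=\zeta_s+\zeta_u$ along its positive and negative eigenspaces, respectively. Fix $\de\in(0,\ga)$ smaller than the absolute values of all its eigenvalues, and put
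\EQ{
 \Theta(\tau):=\bigl(\tau^{(1+\ga)/2}b,\ \tau^\de\zeta_u,\ \tau^{1/a+\de}\vartheta\bigr).}
Let $|\Theta|$ denote the maximum of the Euclidean norms of the three components.

\emph{Step 2: The remainder.} Let $m$ be large, and assume $\|\vec r(m)\|_\cH\lec m^{-(1+\ga)/2}$. We follow the solution as long as the decomposition holds and
\EQ{ \label{boot}
 |\Theta|\le1,\quad\tau^\de|\zeta_s|\le1.}
Then $d_{0j}=\bar\rho+O(1)$, and $d_{ij}=2\bar\rho+O(1)$ for $1\le i<j\le k$. So $q$ is comparable to $\tau^{-1}$, and the outer solitons interact only at the order $\tau^{-2}$.

Fix $M$ such that $Ce^{-cM}\le1/4$ in \eqref{lin}. By \eqref{eq z}, the centers move by $o(1)$ in time $M$, so we may freeze them in \eqref{eq r}. As long as $\vec r$ is small, the Duhamel formula gives, for $0\le s\le M$,
\[
 \|\vec r(\tau+s)\|_\cH\le(Ce^{-cs}+\tfrac14)\|\vec r(\tau)\|_\cH+C_M\tau^{-(1+\ga)/2}.
\]
By iteration,
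\EQ{ \label{r small}
 \|\vec r(\tau)\|_\cH\lec\tau^{-(1+\ga)/2},}
with a constant independent of $m$. In particular, the solution and its decomposition persist as long as \eqref{boot} holds.

\emph{Step 3: The centers.} We have
\[
 \cosh d_{0j}=\tfrac12e^{\rho_j}(\LR x-\theta_j\cdot x)+\tfrac12e^{-\rho_j}(\LR x+\theta_j\cdot x).
\]
Hence, up to errors $O(\tau^{-1/a})$, we have $d_{0j}=\rho_j+B_j(x)$ and $\na_xd_{0j}=\na B_j$, and $\na_{z_j}d_{0j}$ is the unit radial vector. Since $c_*e^{-a\bar\rho}=\p_\tau\bar\rho=(a\tau)^{-1}$, the equations \eqref{eq z} and \eqref{r small} yield
\begin{align*}
 a\tau\dot y_j&=e^{-a(y_j+B_j)}-1+O(\tau^{-\ga}),\\
 a\tau\dot x&=\sum_je^{-a(y_j+B_j)}\na B_j+O(|x|^2+\tau^{-\ga}),
\end{align*}
and $|\dot\theta_j|\sinh\rho_j\lec\tau^{-1-\ga}$. The main terms on the right are the components of $-\na\Psi$. Using \eqref{eq b} as well, we obtain
\EQ{
 &\tau\dot\zeta=-\mathsf H\zeta+o(\tau^{-\de}),\quad\tau\dot\vartheta=o(\tau^{-1/a-\de}),\\
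 &\dot b=b+o(\tau^{-(1+\ga)/2}),}
uniformly as $m\to\I$. Therefore $\tau^\de|\zeta_s|$ has a negative derivative whenever it equals $1$. The norm of each component of $\Theta$ has a positive derivative whenever it equals $1$.

\emph{Step 4: Choice of the data.} A vector $\Theta^0$ with $|\Theta^0|\le2$, together with $\zeta_s=0$, determines centers $z^0$ and coefficients $b^0$ at time $m$. Let $\vec v(m)$ be
\[
 \sum_{j=0}^k\bigl[\s_j\vec Q_{z_j^0}+b_j^0(\psi_{z_j^0},\psi_{z_j^0})\bigr],
\]
multiplied by a smooth cut-off to a ball. The ball is independent of $\Theta^0$, and so large that the cut-off changes this sum by less than $m^{-1}$ in $\cH$. Since $\psi_z\perp\na_zQ_z$ and $\LR{Q_i,Q_j}\lec q^{1/2}$, the modulated centers and unstable modes at time $m$ are within $O(m^{-1})$ of $z^0$ and $b^0$. So for large $m$,
\[
 |\Theta(m)-\Theta^0|\le\tfrac12,\quad m^\de|\zeta_s(m)|\le\tfrac12,\quad\|\vec r(m)\|_\cH\lec m^{-(1+\ga)/2}.
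\]
Let $\tau^*$ be the first time in $[m,\I)$ at which $|\Theta|\ge1$, and suppose that it exists for every $\Theta^0$. By Step 3, $\tau^*$ is continuous in $\Theta^0$, and $\tau^*=m$ when $|\Theta^0|=2$. Then $\Theta^0\mapsto\Theta(\tau^*)$ is a continuous map of the ball which has no zero, and is within $1/2$ of the identity on the boundary. This contradicts Brouwer's theorem.

Hence \eqref{boot} holds for all $\tau\ge m$ for some $\Theta^0$. For this solution we have $d(z_0,o)+d(z_j,\bar z_j)\lec\tau^{-\de}$, and \eqref{star} follows from \eqref{r small}.
\end{proof}

\section{Difference estimate and collapse of multi-solitons} \label{sect:col}
Let $P$ be any $K$-soliton point. We compare $v_P$ with $v_{P+X}$ for small $X\ne0$.

\subsection{Direction of the instability}
The Euclidean length of $X$ in the rest frame of $z\in\Hy$ is given by
\EQ{ \label{frame}
 |X|_z^2:=2(X|z)^2-(X|X),\quad\text{and satisfies}\quad|X|_{\tilde z}\le e^{d(z,\tilde z)}|X|_z.}
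Since $|\dot z_j|\to0$, the logarithmic derivative of $e^\tau|X|_{z_j(\tau)}$ lies in $[\frac12,\frac32]$ after some time independent of $X$. For small $X$, we can therefore define a large time $\tau_j(X)$ and a number $\mu_j(X)\in[-1,1]$ by
\EQ{ \label{def mu}
 e^{\tau_j}|X|_{z_j(\tau_j)}=1,\quad\mu_j(X):=e^{\tau_j}(X|z_j(\tau_j)).}
We have $\tau_j(X)\to\I$ as $X\to0$. This is the time at which the $j$-th soliton notices the change of the vertex, and $\mu_j$ measures its unstable mode at that time. The differences $\tau_i-\tau_j$ need not be bounded.

\begin{prop} \label{prop:col}
Let $0\ne X_n\to0$ be such that $P+X_n$ is on the blow-up surface, and suppose that $\mu_j(X_n)\to\mu_j$ for each $j$. Then $\max_j\mu_j=0$, and there are times $s_n\to\I$ such that
\EQ{ \label{survive}
 \Bigl\|\vec v_{P+X_n}(s_n)-\sum_{j:\,\mu_j=0}\s_j\vec Q_{z_j(s_n)}\Bigr\|_\cH\to0.}
\end{prop}
\begin{proof}
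Write $v_n:=v_{P+X_n}$ and $\tau_j:=\tau_j(X_n)$. Each $v_n$ is global and obeys \eqref{bound}.

\emph{Step 1: The approximate solution.} Put
\[
 \be_j(\tau):=\mu_je^{\tau-\tau_j},\quad\vec R_n:=\sum_j\s_j\vec Q_{z_j(\tau),\be_j(\tau)},\quad\vec w:=\vec v_n-\vec R_n.
\]
The first components of $\vec R_n$ and $\vec w$ are denoted by $R_n$ and $w$. Fix $\eta\in(0,\frac12)$. If some $\mu_j$ is positive, let $s_n$ be the time at which $\max_j\be_j=1-\eta$. Otherwise let $s_n:=\max_j\tau_j+1/\eta$. By \eqref{frame} and \eqref{def mu},
\[
 -(X_n|X_n)=(1-2\mu_i(X_n)^2)e^{-2\tau_i}\quad\text{for every }i.
\]
Hence $\mu_j=0$ implies $\tau_j\ge\max_i\tau_i-o(1)$. So in both cases there is $\ell_0$, independent of $n$, such that
\EQ{ \label{last}
 \mu_j\ge0\implies s_n\le\tau_j+\ell_0.}

We work on $[m,s_n]$ for a large fixed $m$. We denote by $\e_{m,n}$ any quantity satisfying $\lim_{m\to\I}\limsup_{n\to\I}\e_{m,n}=0$. Each term of $\vec R_n$ is an exact solution if its center is frozen. So $\vec R_n$ solves the first order form of \eqref{DKG} with $G=0$, up to an error whose $\cH$ norm is at most
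\[
 C_\eta\Bigl(|\dot z|+\sum_{i\ne j}\|Q_{z_i}^{p-1}Q_{z_j}\|_2\Bigr)\le\e_{m,n}.
\]
Moreover $\|\vec w(m)\|_\cH\le\e_{m,n}$, by \eqref{Ksol} and the continuity with respect to the vertex.

\emph{Step 2: Use of the symmetry.} We claim that for each $\varrho>1$ and all sufficiently large $\ell$,
\EQ{ \label{pin}
 \sup_{m\le\tau\le\tau_j-\ell}\int_{\tau-1}^\tau\|w(s)\|_{L^2(B_\varrho(z_j(s)))}\,ds\le\e_{m,n}.}
For such a $\tau$, take a Lorentz transformation $\Lambda$ with $\Lambda o=z_j(\tau)$, and put
\[
 U_\tau(Y):=e^{-a\tau}U(P-e^{-\tau}\Lambda Y),\quad\tilde X:=e^\tau\Lambda^{-1}X_n.
\]
Then $|\tilde X|=e^\tau|X_n|_{z_j(\tau)}\le e^{-\ell/2}$, and we have the exact identities
\EQ{ \label{sym}
 v_P(\tau+s,\Lambda\xi)&=e^{-as}U_\tau(e^{-s}\xi),\\
 v_n(\tau+s,\Lambda\xi)&=e^{-as}U_\tau(e^{-s}\xi-\tilde X).}
By the first identity and \eqref{Ksol}, we have $U_\tau\to\s_j\kappa(Y^0)^{-a}$ in $L^2_{loc}(\Gamma)$ as $\tau\to\I$. If $\ell$ is large, then the points $e^{-s}\xi-\tilde X$ with $s\in[-1,0]$ and $\xi\in B_{\varrho+1}(o)$ lie in a fixed compact subset of $\Gamma$. So the second identity gives
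\[
 \|v_n(\tau+s,\Lambda\xi)-\s_jQ_{o,e^s\tilde X^0}(\xi)\|_{L^2([-1,0]\times B_{\varrho+1}(o))}\le\e_{m,n}.
\]
Here $\tilde X^0=e^\tau(X_n|z_j(\tau))$, and $\tilde X^0-\be_j(\tau)\to0$ as $n\to\I$, uniformly for $m\le\tau\le\tau_j$. Indeed, both terms are bounded by $e^{(\tau-\tau_j)/2}$, while $d(z_j(\tau),z_j(\tau_j))\to0$ if $\tau_j-\tau$ stays bounded. Finally, the other terms of $R_n$ are bounded by $C_\eta Q_{z_i}$, so they are negligible near $z_j$. This proves \eqref{pin}.

\emph{Step 3: The difference estimate.} With a constant independent of $\eta$, we have
\EQ{ \label{pot}
 \|f(v_n)-f(R_n)\|_2\lec\sum_j\|Q_{z_j,\be_j}^{p-1}w\|_2+\|w\|_{H^1}^p.}
Take $\ell>\ell_0$, and estimate the $j$-th term in three ranges of $\tau\le s_n$.
\begin{itemize}
\item If $\tau\le\tau_j-\ell$, it is at most $Ce^{-2\varrho}\|w\|_2+C\|w\|_{L^2(B_\varrho(z_j))}$.
\item If $|\tau-\tau_j|\le\ell$, it is at most $C_\eta\|w\|_2$.
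\item If $\tau\ge\tau_j+\ell$, then $\mu_j<0$ by \eqref{last}, and it is at most $C\mu_j^{-2}e^{-2\ell}\|w\|_2$.
\end{itemize}
Let $\mathcal I:=\bigcup_j[\tau_j-\ell,\tau_j+\ell]$, and choose first $\varrho$ and then $\ell$ large. As long as $\vec w$ is small, the Duhamel formula with \eqref{G}, \eqref{free} and \eqref{pin} yields
\[
 \|\vec w(\tau)\|_\cH\le\e_{m,n}+\int_m^\tau e^{-\al(\tau-s)/2}\bigl(\tfrac\al4+C_\eta1_{\mathcal I}(s)\bigr)\|\vec w(s)\|_\cH\,ds.
\]
The measure of $\mathcal I$ is at most $2K\ell$, which is independent of $m$ and $n$. By Gronwall's inequality and continuity in time, $\|\vec w\|_\cH\le\e_{m,n}$ on $[m,s_n]$. Since $m$ is arbitrary, we conclude that
\EQ{ \label{approx}
 \|\vec v_n(s_n)-\vec R_n(s_n)\|_\cH\to0.}

\emph{Step 4: Conclusion.} If some $\mu_j$ is positive, then \eqref{approx} and the separation of the centers give
\[
 \liminf_{n\to\I}\|v_n(s_n)\|_{p+1}\ge\|Q_{o,1-\eta}\|_{p+1}.
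\]
For small $\eta$ this contradicts \eqref{bound}. So all $\mu_j\le0$. At time $s_n$, the terms of $\vec R_n$ with $\mu_j<0$ have $\be_j\le\mu_je^{1/\eta}$. They tend to $0$ in $\cH$ as $\eta\to0$, uniformly in $n$. Letting $\eta\to0$ slowly with $n$, we obtain \eqref{survive}. The sum there is not empty, because of \eqref{small}.
\end{proof}

By passing to subsequences, we have thus obtained
\EQ{ \label{envelope}
 \max_j\mu_j(X)\to0\quad\text{as }X\to0\text{ with }P+X\text{ on the blow-up surface}.}

\subsection{Proof of Theorem \ref{thm:shape}}
Let $X=(t,x)$ with $t=T(x_0+x)-T(x_0)$, so that $|x|\le|X|\le\sqrt2|x|$. For any $z\in\Hy$ we have $(X|z)=z^0(t-\nu(z)\cdot x)$ and $|X|_z\le2z^0|X|$. So the number $t-\nu(z_j(\tau_j))\cdot x$ has the sign of $\mu_j(X)$, and its absolute value is at most $2|\mu_j(X)||X|$. By \eqref{envelope},
\[
 t=\min_j\nu(z_j(\tau_j))\cdot x+o(|x|).
\]
It remains to replace $\tau_j$ by $\tau_*:=-\log|x|$. Let $\rho:=d(o,z_j(\tau_*))$. By \eqref{frame} and \eqref{def mu}, we have $|\tau_j-\tau_*|\le2\rho+1$. Between these two times, $z_j$ travels a distance $o(\rho+1)$. Since the derivative of $\nu$ at $z$ has norm at most $1/z^0$, we get
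\[
 |\nu(z_j(\tau_j))-\nu(z_j(\tau_*))|\le o(1)(\rho+1)e^{-\rho/2}=o(1).
\]
This proves \eqref{shape}, for \eqref{NLW} as well as for \eqref{forced}. \qed

\section{Merger of positive solitons} \label{sect:merge}
\begin{prop} \label{prop:merge}
Let $N\le3$. There is $\e>0$ with the following property. Let $P$ be on the blow-up surface, and suppose that
\EQ{ \label{pos}
 \Bigl\|\vec v_P(\tau_0)-\sum_j\vec Q_{z_j}\Bigr\|_\cH<\e}
for some $\tau_0\ge1/\e$ and finitely many $z_j\in\Hy$. Then there is $z(P)\in\Hy$ such that $\vec v_P(\tau)\to\vec Q_{z(P)}$ in $\cH$. Moreover, $z(P)$ is continuous on the set of such points $P$.
\end{prop}
\begin{proof}
Write $v=v_P$.

\emph{Step 1: The negative part decays.} Let $\mathcal K(s)F$ be the first component of $S(s)(0,F)$. Under \eqref{def v}, the Duhamel operator of \eqref{DKG} corresponds to convolution with the forward fundamental solution of $\Box$, which is a positive measure for $N\le3$. Hence $F\ge0$ implies $\mathcal K(s)F\ge0$. By \eqref{free}, the first component of $S(\tau)\vec Q_z$ is
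\[
 \int_\tau^\I\mathcal K(s)Q_z^p\,ds\ge0.
\]
Therefore the Duhamel formula from $\tau_0$ gives, for $v_-:=\max(-v,0)$,
\[
 v_-(\tau)\le|h(\tau)|+\int_{\tau_0}^\tau\mathcal K(\tau-s)v_-(s)^p\,ds.
\]
Here $h$ is the contribution of $G$ and of the error in \eqref{pos}, so $\|h(\tau)\|_{H^1}\lec\e e^{-c(\tau-\tau_0)}$. By the Sobolev inequality,
\[
 \|v_-(\tau)\|_{2p}\lec\e e^{-c(\tau-\tau_0)}+\int_{\tau_0}^\tau e^{-\al(\tau-s)/2}\|v_-(s)\|_{2p}^p\,ds.
\]
For small $\e$, it follows that $\|v_-(\tau)\|_{2p}\to0$.

\emph{Step 2: Decomposition into positive solitons.} Let $\tau_n\to\I$. By Lemma \ref{lem:bound}, the sequence $\phi_n:=v(\tau_n)$ is bounded in $H^1$ and $J'(\phi_n)\to0$ in $H^{-1}$. We apply the concentration compactness argument of Lions \cite{Li}. If $\sup_z\|\phi_n\|_{L^2(B_1(z))}\to0$, then $\phi_n\to0$ in $L^{p+1}$, and hence in $H^1$. Otherwise, after a subsequence and isometries, $\phi_n$ converges weakly to a stationary solution $\phi\ne0$. By local compactness and the inequality
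\[
 |f(\phi+w)-f(\phi)-f(w)|\lec|\phi|^{p-1}|w|+|\phi||w|^{p-1},
\]
we again have $J'(\phi_n-\phi)\to0$. The squared $H^1$ norm has decreased by $\|\phi\|_{H^1}^2\ge c$, up to $o(1)$. So after finitely many steps, $v(\tau_n)$ is written as a sum of stationary solutions with mutually diverging centers, plus an error tending to $0$ in $H^1$.

Each of these solutions is a weak limit of isometric images of $v(\tau_n)$. It is non-negative by Step 1, and so it is a soliton by Lemma \ref{lem:unique}. Their number $l$ is determined by $E_\I=lJ(Q_o)$, and $l\ge1$ by \eqref{small}. Since the sequence $\tau_n$ was arbitrary, we have for large $\tau$, in the notation of Section \ref{sect:exp},
\EQ{ \label{decomp}
 v=R+r,\quad R=\sum_{j=1}^lQ_{z_j},\quad q+\|r\|_{H^1}\to0.}
By a small change of the centers, we may assume $\LR{r,\na_{z_j}Q_j}=0$ for all $j$.

\emph{Step 3: A \L ojasiewicz inequality.} For small $q$, this orthogonality implies
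\[
 \|r\|_{H^1}\lec\|(A-V)r\|_{H^{-1}}.
\]
Otherwise there is a sequence with $q\to0$, $\|r\|_{H^1}=1$ and $(A-V)r\to0$. Its weak limit around each center belongs to the kernel of the linearized operator and is orthogonal to it, so it vanishes. Then $Vr\to0$ in $L^2$, and so $r\to0$ in $H^1$, a contradiction.

By Lemma \ref{lem:int}, it follows that $\|r\|_{H^1}\lec\res(\vec v)+q^{1/2+\ga}$. All the signs in \eqref{JR} are now equal, so
\EQ{ \label{Loj}
 E(\vec v)-lJ(Q_o)\le-cq+Cq^{1+2\ga}+C\res(\vec v)^2\le C\res(\vec v)^2.}
This inequality holds whenever $q+\|r\|_{H^1}$ is smaller than a fixed constant.

\emph{Step 4: Convergence.} Following Haraux and Jendoubi \cite{HJ}, let
\[
 H(\tau):=E(\vec v)-E_\I+c\LR{A^{-1}J'(v),\dot v}+C\int_\tau^\I\|G\|_2^2.
\]
Multiplication by $f'(v)$ is bounded from $H^1$ to $L^2$, and hence from $L^2$ to $H^{-1}$. Therefore
\begin{align*}
 \p_\tau\LR{A^{-1}J'(v),\dot v}&=\LR{\dot v-A^{-1}(f'(v)\dot v),\dot v}+\LR{A^{-1}J'(v),G-2\al\dot v-J'(v)}\\
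 &\le-\tfrac12\|J'(v)\|_{H^{-1}}^2+C\|\dot v\|_2^2+C\|G\|_2^2.
\end{align*}
With suitable constants in $H$, we get $\dot H\le-c\,\res(\vec v)^2$. Since $H\to0$, we have $H\ge0$. On any interval $[m,m']$ where \eqref{Loj} holds, we also have $H\lec\res(\vec v)^2+e^{-2\tau}$, and so $H(\tau)\lec(H(m)+e^{-m})e^{-c(\tau-m)}$. Using the Schwarz inequality on unit intervals and summing, we obtain
\EQ{ \label{length}
 \int_m^{m'}\|\dot v\|_2\,d\tau\lec(H(m)+e^{-m})^{1/2}.}
We may take $m'=\I$ for large $m$. Thus $v(\tau)$ converges in $L^2$. In view of \eqref{decomp}, this forces $l=1$ and the convergence of the center to some $z(P)$. Since $\|\dot v\|_2\to0$, we get $\vec v\to\vec Q_{z(P)}$ in $\cH$.

\emph{Step 5: Continuity.} Let $P_n\to P$ be points satisfying the hypothesis. They all have $E_\I=J(Q_o)$. Use the notation $\e_{m,n}$ of the previous section. For $v_n:=v_{P_n}$, both $H(m)$ and $\|\vec v_n(m)-\vec Q_{z(P)}\|_\cH$ are at most $\e_{m,n}$. As long as $\vec v_n$ stays in a small fixed neighborhood of $\vec Q_{z(P)}$, the estimate \eqref{length} gives $\|v_n-Q_{z(P)}\|_2\le\e_{m,n}$. Then \eqref{holder} and the Duhamel formula give $\|\vec v_n-\vec Q_{z(P)}\|_\cH\le\e_{m,n}$. So $\vec v_n$ never leaves that neighborhood, and $z(P_n)\to z(P)$.
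\end{proof}

Steps 3 and 4 show in particular that two or more solitons of the same sign cannot separate forever. On $\R^N$, this was proved in \cite{CMYZ} for two solitons and in \cite{CD} in general.

\section{Blow-up surfaces with a prescribed vertex} \label{sect:proof}
We now prove Theorem \ref{thm:main}. Let $\Omega=\{\om_1,\dots,\om_k\}$, and put $Y_j:=(1,\om_j)$.

\subsection{Balancing the directions}
Let $z\in\Hy$ and $\rho=d(o,z)$. Then $(z|Y_j)\ge e^{-\rho}$ for all $j$, and $(z|Y_j)\ge ce^\rho$ for all $j$ with at most one exception. Hence
\[
 \sum_j\log(z|Y_j)\ge(k-2)\rho-C.
\]
Since $k\ge3$, the left side has a minimum point $z_*\in\Hy$, at which
\EQ{ \label{bary}
 \sum_j\frac{Y_j}{(z_*|Y_j)}=kz_*.}
Take a Lorentz transformation $\Lambda$ with $\Lambda o=z_*$. Then $\Lambda^{-1}Y_j/(z_*|Y_j)=(1,\tilde\om_j)$, where the $\tilde\om_j$ are distinct unit vectors with sum zero. Apply Proposition \ref{prop:star} to them, and transport the solution by $\Lambda$. We obtain a solution $v$ on $[m,\I)$ which satisfies \eqref{Ksol} with one negative soliton at $z_0\equiv z_*$, and $k$ positive ones at $z_j=\Lambda\bar z_j$. Moreover,
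\EQ{ \label{slopes}
 \nu(z_j(\tau))\to\om_j\quad(1\le j\le k).}
By \eqref{bary}, $\nu(z_*)$ is a convex combination of the $\om_j$ with positive weights.

\subsection{The tangent cone}
By the finite speed of propagation, $v$ has compact support in $[m,m+1]\times\Hy$. Let $\tilde\chi(\tau)$ be smooth, equal to $0$ near $\tau\le m$ and to $1$ for $\tau\ge m+1$. Define $U$ on $-\Gamma$ by
\[
 U(-e^{-\tau}\xi):=e^{a\tau}\tilde\chi(\tau)v(\tau,\xi).
\]
Then $g:=\Box U-f(U)$ is in $L^2$ and has compact support in $-\Gamma$. Extend $g$ by zero, and extend $U$ to the maximal solution of \eqref{forced}. Then $v_0=\tilde\chi v$. By \eqref{inside}, the origin is on the blow-up surface, and it is a $(k+1)$-soliton point. Since $\nu(z_*)\cdot x\ge\min_j\om_j\cdot x$, Theorem \ref{thm:shape} and \eqref{slopes} give
\EQ{ \label{cone0}
 T(x)=\min_j\om_j\cdot x+o(|x|).}

\subsection{Regularity around the vertex}
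Suppose that $N\le3$ and that $\Omega$ is not contained in an affine hyperplane. Then $\nu(z_*)$ is an interior point of the convex hull of $\Omega$, so
\[
 \nu(z_*)\cdot x\ge\min_j\om_j\cdot x+c|x|.
\]
By \eqref{cone0}, every small $X\ne0$ on the surface satisfies $(X|z_*)\le-c|X|$, and hence $\mu_0(X)\le-c$. So the negative soliton never appears in \eqref{survive}. Arguing with sequences, we see from Proposition \ref{prop:col} that \eqref{pos} holds at every point of the surface in a punctured neighborhood of the origin.

By Proposition \ref{prop:merge}, each such point $P=(T(x),x)$ is a positive $1$-soliton point with the constant center $z(P)$. Theorem \ref{thm:shape} with $K=1$ shows that $T$ is differentiable at $x$, with
\[
 \na T(x)=\nu(z(P)).
\]
This vector has length less than $1$, and it depends continuously on $x$.

\subsection{Return to the Cauchy problem}
Now let $N$ and $\Omega$ be general again. For a past directed null vector $X$, \eqref{frame} gives $\mu_j(X)=-1/\sqrt2$ for all $j$. By \eqref{envelope}, all such $X$ that are small enough lie strictly below the surface. Hence for small $\la>0$, the closed disk $\{t=-\la,\ |x|\le\la\}$ lies in the open set $\{t<T(x)\}$, and $g=0$ for $t\ge-\la$. The same holds for a slightly larger closed disk, on which $(U,\p_tU)$ has finite energy.

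Extend these data to a compactly supported element of $H^1(\R^N)\times L^2(\R^N)$, and let $u$ be the corresponding solution of $\Box u=f(u)$ for $t\ge-\la$. The backward cones of all points near the origin meet $t=-\la$ inside the larger disk. So $u=U$ in those cones wherever either of them is defined for $t\ge-\la$, and the two blow-up surfaces agree near the origin.

The soliton decompositions are not changed either. Indeed, the new function $v_P$ is the old one multiplied by a cut-off $\chi(t)$. This factor has bounded derivatives in $(\tau,\xi)$ and equals $1$ for $\xi^0\le ce^\tau$, while $d(o,z_j)=O(\log\tau)$.

A translation in time and the scaling of \eqref{NLW} make the initial time $0$ and $T(0)=1$. The proof of Theorem \ref{thm:main} is complete. \qed

\begin{remark}
The formula \eqref{envelope} also gives the distance from the surface to the light cone. Let $\sum\om_j=0$, so that we may take $z_*=o$ and $z_j=\bar z_j$. On the ray $x=-\la\om_j$ we have $\mu_i\le-c$ for $i\ne j$, and so $\mu_j\to0$. If we write $T(x)-T(0)=-\la\tanh\rho$, this means $\rho-\bar\rho(\tau_j)\to0$. Since $\tau_j/|\log\la|\to1$, we obtain
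\[
 T(-\la\om_j)=T(0)-\la+(2+o(1))\frac\la{(ac_*|\log\la|)^{p-1}}\quad(\la\to+0).
\]
The power of the logarithm does not depend on the number of faces. It is the one found in \cite{MZ12b,CZ} for three solitons on the line.
\end{remark}

\end{document}
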